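\documentclass[10pt]{article}

\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}
\hypersetup{colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue}
\setlist{topsep=0.35em,itemsep=0.15em,parsep=0pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ex}{\mathrm{ex}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\T}{\mathsf T}

\title{{\Large\bf The Erd\H{o}s matching problem for arbitrary graphs}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every graph $F$ and all $1\le s\le n/v(F)$, we determine up to $o(n^2)$
the largest number of edges in an $n$-vertex graph without $s$ vertex-disjoint
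copies of $F$. More generally, we determine $\ex(n,H)$ up to $o(n^2)$ for every
bounded-degree graph $H$ on at most $n$ vertices whose components have order
$o(n)$. In every case, an asymptotically extremal graph is obtained from three
complete multipartite graphs by joining them in one of three fixed ways.

The proof reduces the problem to a finite list of boards, each with at most
$3\Delta(H)+5$ vertices. It follows that the limiting density for $F$ is a
computable, piecewise quadratic function of $s/n$. For complete multipartite
$F$ we give this function in closed form. No step is computer-assisted.
\end{abstract}

\section{Introduction}

An \emph{$r$-graph} is a family of $r$-element subsets of a vertex set, and a
graph is a $2$-graph. We write $v(G)$ and $|G|$ for the numbers of vertices and
edges of $G$. The Tur\'an number $\ex(n,H)$ is the largest number of edges in an
$n$-vertex $r$-graph containing no copy of $H$. Let $sF$ denote the union of $s$
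vertex-disjoint copies of $F$.

In the 1960s, Erd\H{o}s \cite{Erdos1962,Erdos1965} initiated the study of the
following problem.

\begin{problem}\label{prob:main}
Given an $r$-graph $F$, determine $\ex(n,sF)$ for all $1\le s\le n/v(F)$.
\end{problem}

When $F$ is a single edge, the Erd\H{o}s Matching Conjecture \cite{Erdos1965}
predicts the value
\[
 \max\left\{\binom{rs-1}{r},\ \binom nr-\binom{n-s+1}{r}\right\}.
\]
This is a theorem of Erd\H{o}s and Gallai \cite{EG1959} for $r=2$ and of Frankl
\cite{Frankl2017} for $r=3$. Hou, Hu, and Liu \cite{HHL2026} proved it for $r=4$
and large $s$ by reducing it to an optimization on a finite board. Following
work of Cao, Liu, and Zhang \cite{CLZ2026}, it was proved for every fixed $r$
and large $s$ by Chi, Sun, and Wang \cite{CSW2026}. The conjecture remains open
for small $s$, and the present paper does not settle those cases.

Much less is known when $F$ has more than one edge, even for graphs and even
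asymptotically. The case $s=1$ is the Erd\H{o}s--Stone--Simonovits theorem
\cite{ES1946,ES1966}. For cliques, Erd\H{o}s \cite{Erdos1962} and Moon
\cite{Moon1968} treated small $s$, and Akiyama and Frankl \cite{AF1985} treated
the largest $s$. Allen, B\"ottcher, Hladk\'y, and Piguet \cite{ABHP2015} solved
the case $F=K_3$ for large $n$ and found four extremal constructions. They raised
the problem for larger cliques and for general $3$-chromatic graphs. Hou, Hu,
Liu, and Zhang \cite{HHLZ2025} solved the case $F=K_4$ asymptotically, with five
constructions. For bipartite $F$, Grosu and Hladk\'y \cite{GH2012} proved an
upper bound which is asymptotically tight for certain classes. Chen, Liu, Sun,
and Wang \cite{CLSW2025} found a new construction for a six-vertex tree, which
refuted a generalization of the Erd\H{o}s Matching Conjecture proposed by Lang
\cite{Lang2023}. By contrast, the minimum-degree version was solved for cliques
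by Hajnal and Szemer\'edi \cite{HS1970}, and asymptotically for all graphs by
Koml\'os \cite{Komlos2000}.

We solve Problem~\ref{prob:main} asymptotically for every graph $F$. A
\emph{template} is a finite graph in which loops are allowed. A \emph{blow-up}
of a template replaces each looped vertex by a clique, each other vertex by an
independent set, and each edge by a complete bipartite graph.

\begin{definition}\label{def:board}
A \emph{board} is a template whose vertex set is partitioned into three possibly
empty cliques $U,P,Q$, each containing at most one loop, such that $U$ is
completely joined to $P\cup Q$ and one of the following holds.
\begin{enumerate}[label=(\Roman*)]
\item There are no edges between $P$ and $Q$.
\item For some loopless $p\in P$ and $q\in Q$, the only edge between $P$ and $Q$ is $pq$.
\item For some loopless $p\in P$ and $q\in Q$, the edges between $P$ and $Q$ are
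those joining $q$ to $P\setminus\{p\}$.
\end{enumerate}
\end{definition}

Our main result does not require the components of the forbidden graph to be
isomorphic or of bounded order.

\begin{theorem}\label{thm:main}
For every $\Delta\ge1$ and $\varepsilon>0$ there are $\eta>0$ and $n_0$ such that
the following holds for $n\ge n_0$. Let $H$ be a graph with at least one edge, at
most $n$ vertices, maximum degree at most $\Delta$, and no component of order
greater than $\eta n$. Then some $H$-free $n$-vertex blow-up $G$ of a board with
at most $3\Delta+5$ vertices satisfies
\[
 |G|\ge \ex(n,H)-\varepsilon n^2 .
\]
\end{theorem}

The extremal density is the value of a finite optimization. For a template $R$,
let $M=M(R)$ be the matrix with $M_{uv}=0$ if $uv$ is an edge (a loop when $u=v$)
and $M_{uv}=1$ otherwise. A \emph{mass vector} is a probability vector $m$ on
$V(R)$, and its \emph{defect} is
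\[
 D(R,m)\coloneqq m^{\T}Mm .
\]
For a \emph{weight vector} $w\in[0,\infty)^{V(R)}$, put
\[
 c_F(R,w)\coloneqq\min\Big\{\sum_{v\in V(F)}w_{\varphi(v)}:\
 \varphi\colon F\to R\text{ is a homomorphism}\Big\},
\]
where $\min\emptyset=\infty$. Call $(R,m,w)$ \emph{$(F,x)$-feasible} if
$c_F(R,w)\ge1$ and $m\cdot w\le x$, and define
\[
 \delta_F(x)\coloneqq\inf\{D(R,m):(R,m,w)\text{ is $(F,x)$-feasible}\}.
\]
Deleting isolated vertices from $H$ does not change $\ex(n,H)$ when $v(H)\le n$.
We therefore assume from now on that $F$ and $H$ have no isolated vertices.

\begin{theorem}\label{thm:formula}
Let $F$ be a graph with maximum degree $\Delta$. Uniformly for $1\le s\le n/v(F)$,
\[
 \ex(n,sF)=\big(1-\delta_F(s/n)\big)\frac{n^2}{2}+o(n^2).
\]
The infimum defining $\delta_F(x)$ is attained on a board with at most
$3\Delta+5$ vertices. The function $\delta_F$ consists of finitely many quadratic
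pieces with rational coefficients, and these can be computed from $F$.
\end{theorem}

For complete multipartite graphs we carry out the optimization.

\begin{theorem}\label{thm:multipartite}
Let $F$ be the complete $r$-partite graph with class sizes $a_1\le\dots\le a_r$,
where $r\ge2$. Let $0\le x\le1/v(F)$ and put $\xi_j\coloneqq(a_1+\dots+a_j)x$. Then
$\delta_F(x)$ is the least of the following numbers, each counted only under the
stated condition:
\begin{align*}
 \alpha_j&\coloneqq\frac{(1-\xi_j)^2}{r-j} &&\text{for }1\le j\le r-1,\\
 \beta_2&\coloneqq\frac1{r-1}-\xi_2^2 &&\text{if }\xi_2\le\frac1{r-1},\\
 \beta_3&\coloneqq\frac{1-((r-1)\xi_3-1)^2}{r-1}
   &&\text{if }r\ge3\text{ and }\frac1{r-1}\le\xi_3\le\frac1{r-2},\\
 \beta_r&\coloneqq\frac{1-((r-1)\xi_r-(r-2))^2}{r-1} &&\text{if }\xi_r\ge\frac{r-2}{r-1}.
\end{align*}
\end{theorem}

The two expressions for $\beta_r$ agree when $r\in\{2,3\}$. The constructions in
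Theorem~\ref{thm:multipartite} are all of type (I).
Section~\ref{sec:example} gives a $3$-chromatic graph for which type (I) is not
enough. We do not know whether (II) and (III) are both needed.

The proof has two stages. In Section~\ref{sec:criterion} we pass from graphs to
templates by regularity and linear programming duality. This stage is standard,
and fractional covers were used for tilings in this way by Hladk\'y, Hu, and
Piguet \cite{HHP2021}. In Sections~\ref{sec:reduced} and~\ref{sec:boards} we pass
from templates to boards. Moving mass until a vertex disappears is the method of
Zykov \cite{Zykov1949} and of Motzkin and Straus \cite{MS1965}, and F\"uredi and
Maleki \cite{FM2017} adapted it to problems with several constraints. The new
step is an inequality for signed vectors, Lemma~\ref{lem:key}, and the
classification that it yields. The classification does not depend on $F$.
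Theorems~\ref{thm:main} and~\ref{thm:formula} are proved in
Section~\ref{sec:proof}, and Theorem~\ref{thm:multipartite} in
Section~\ref{sec:multipartite}.

\section{A template criterion for general graphs}\label{sec:criterion}

For a vector $z$ and a vertex set $S$, write $z(S)=\sum_{v\in S}z_v$. We write
$\mathbf 1$ for the all-ones vector and $e_v$ for the unit vector at $v$.

\subsection{Feasible triples}

\begin{lemma}\label{lem:basic}
The following statements hold.
\begin{enumerate}[label=(\roman*)]
\item In the definition of $\delta_F(x)$ one may require that $R$ is loopless and $w\le1$.
\item $\delta_F((1-\theta)x)\le\delta_F(x)+2\theta$ for $0\le\theta\le1$.
\item $\delta_{sF}(x)=\delta_F(sx)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Replacing $w_v$ by $\min\{w_v,1\}$ preserves feasibility. So does replacing each
looped vertex by a loopless clique on $N$ vertices which keep its weight and
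share its mass equally. This raises the defect by at most $1/N$, proving (i).

For (ii), multiply all masses by $1-\theta$ and add an isolated loopless vertex
of mass $\theta$ and weight $0$. No homomorphism from $F$ uses the new vertex,
and the defect rises by at most $2\theta$. Part (iii) follows from
$c_{sF}(R,w)=c_F(R,sw)$.
\end{proof}

\begin{lemma}\label{lem:blowup}
If $(R,m,w)$ is $(H,x)$-feasible and $x<1/n$, then $R$ has an $H$-free $n$-vertex
blow-up with $(1-D(R,m))n^2/2+O(v(R)n)$ edges.
\end{lemma}

\begin{proof}
Give each vertex $v$ a class of size $n_v=\lfloor m_vn\rfloor$, except that one
vertex of least weight also receives all remaining vertices. The number of edges
is as stated, and $\sum_vn_vw_v\le n\,(m\cdot w)<1$. A copy of $H$ would give a
homomorphism $H\to R$ of weight less than $1$.
\end{proof}

\subsection{From graphs to templates}

A pair of disjoint $L$-sets in a graph is \emph{$\zeta$-regular} if any two
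subsets of size at least $\zeta L$, one from each, span a density within $\zeta$
of the density of the pair. We use Szemer\'edi's regularity lemma
\cite{Sz1978} in the following form.

\begin{theorem}[Szemer\'edi]\label{thm:regularity}
For all $\zeta>0$ and $\ell_0$ there is $\ell_1$ such that every graph on
$n\ge\ell_1$ vertices has a vertex partition $V_0,V_1,\dots,V_\ell$ with
$\ell_0\le\ell\le\ell_1$, $|V_0|\le\zeta n$ and $|V_1|=\dots=|V_\ell|$, in which all
but at most $\zeta\ell^2$ pairs $(V_i,V_j)$ with $1\le i<j\le \ell$ are $\zeta$-regular.
\end{theorem}

\begin{lemma}\label{lem:upper}
For every $\Delta\ge1$ and $0<\gamma<1/4$ there are $\eta>0$ and $n_0$ such that
every $H$ as in Theorem~\ref{thm:main} satisfies
\[
 \ex(n,H)\le\big(1-\delta_H(1/n)\big)\frac{n^2}2+4\gamma n^2\qquad\text{for }n\ge n_0.
\]
\end{lemma}

\begin{proof}
Put $\zeta=(\gamma/2)^{\Delta+1}/(\Delta+1)$ and $\ell_0=\lceil1/\gamma\rceil$, and let
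$\ell_1$ be given by Theorem~\ref{thm:regularity}. Choose
$0<\eta<\min\{\zeta/(2\ell_1),\gamma^2/(16\ell_1^3)\}$.

Let $G$ be an $H$-free graph on $n$ vertices. Take a regular partition with
clusters of size $L\ge n/(2\ell_1)$. Let $R$ be the loopless template on $[\ell]$
whose edges are the $\zeta$-regular pairs of density at least $\gamma$, and let
$m$ be uniform. At most $(2\zeta+\gamma)n^2$ edges of $G$ lie outside these pairs, so
\begin{equation}\label{eq:reduced-count}
 |G|\le(1-D(R,m))\frac{n^2}2+2\gamma n^2 .
\end{equation}

We claim that some probability vector $y$ satisfies $c_H(R,y)>(1-\gamma)L$. Suppose
not. By the minimax theorem, there is a random homomorphism $\varphi\colon H\to R$
with $\mathbb E|\varphi^{-1}(i)|\le(1-\gamma)L$ for every $i$. Sample its
restrictions to the components of $H$ independently. The expectations are
unchanged, and each $|\varphi^{-1}(i)|$ now has variance at most $\eta n^2$. By
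Chebyshev's inequality and the choice of $\eta$, some outcome has
$|\varphi^{-1}(i)|\le(1-\gamma/2)L$ for all $i$.

We embed the components one at a time, placing each vertex $v$ in
$V_{\varphi(v)}$. When a component is started, let the candidate set $C(v)$
consist of the unused vertices of $V_{\varphi(v)}$. It has size at least
$\gamma L/2$. Embed the vertices of the component in any order. For the current
vertex $u$, choose an unused image in $C(u)$ with at least $\gamma|C(v)|/2$
neighbours in $C(v)$ for each unembedded neighbour $v$ of $u$. Then restrict
these sets $C(v)$ to the neighbourhood of the image. Candidate sets always have
size at least $(\gamma/2)^{\Delta+1}L=(\Delta+1)\zeta L$. Regularity excludes at
most $\Delta\zeta L$ images, and the current component has used fewer than
$\eta n<\zeta L$ vertices. A choice is thus always possible. Hence $H\subseteq G$,
a contradiction.

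Now $w=y/((1-\gamma)L)$ satisfies $c_H(R,w)\ge1$ and
$m\cdot w=1/((1-\gamma)\ell L)\le1/((1-2\gamma)n)$. Lemma~\ref{lem:basic}(ii) gives
$D(R,m)\ge\delta_H(1/n)-4\gamma$, and \eqref{eq:reduced-count} completes the proof.
\end{proof}

\section{Reduced triples and proof strategy}\label{sec:reduced}

Call $(R,m,w)$ \emph{reduced} if all masses are positive and
\begin{equation}\label{eq:reduced}
 y^{\T}My>0\qquad\text{whenever}\qquad y\ne0,\quad \mathbf 1\cdot y=0,\quad y^{\T}Mm=0 .
\end{equation}
This condition mentions neither $w$ nor $F$.

\begin{lemma}\label{lem:reduce}
For every $(F,x)$-feasible triple $(R,m,w)$ there is a reduced $(F,x)$-feasible
triple $(R',m',w')$ with $D(R',m')\le D(R,m)$, where $R'$ is an induced
subtemplate of $R$ and $w'$ is the restriction of $w$.
\end{lemma}

\begin{proof}
Among the mass vectors $m'$ with $m'\cdot w\le x$, choose one of least defect and,
subject to this, of smallest support. Let $R'$ be induced by the support.
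Deleting vertices does not decrease $c_F$.

Suppose that a vector $y$ on $V(R')$ violates \eqref{eq:reduced}. After changing
its sign if necessary, we have $y\cdot w\le0$. For $t\ge0$, the vector $m'+ty$
satisfies the weight constraint and has defect
$D(R',m')+t^2y^{\T}My\le D(R',m')$. Increasing $t$ until a coordinate vanishes
contradicts the choice of $m'$.
\end{proof}

Let $p,q$ be distinct, nonadjacent and loopless. A real vector $z$ is
\emph{balanced at $pq$} if $(Mz)_p=(Mz)_q$ and $z$ is not a multiple of $e_p-e_q$.
Put
\[
 \Psi(z)\coloneqq2\,(\mathbf 1\cdot z)-z^{\T}Mz .
\]

\begin{lemma}\label{lem:key}
Let $(R,m,w)$ be reduced with defect $D$, and let $z$ be balanced at $pq$. Then
\begin{equation}\label{eq:key1}
 z^{\T}Mz>D\,(\mathbf 1\cdot z)^2\ge0 .
\end{equation}
If $R$ is loopless with clique number $\omega$, then also
\begin{equation}\label{eq:key2}
 \Psi(z)<\omega .
\end{equation}
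\end{lemma}

\begin{proof}
Let $d=e_p-e_q$ and $\sigma=\mathbf 1\cdot z$. Since $d^{\T}Md=0$, condition
\eqref{eq:reduced} gives $d^{\T}Mm\ne0$. We can therefore choose $t$ so that
$y=z+td-\sigma m$ satisfies $y^{\T}Mm=0$, that is, $(z+td)^{\T}Mm=\sigma D$.

Clearly $\mathbf 1\cdot y=0$. If $y=0$, then $0=d^{\T}My=-\sigma d^{\T}Mm$, so $\sigma=0$
and $z=-td$, which is excluded. Hence
\[
 0<y^{\T}My=(z+td)^{\T}M(z+td)-\sigma^2D=z^{\T}Mz-\sigma^2D .
\]
If $R$ is loopless, the Motzkin--Straus theorem \cite{MS1965} states that
$D\ge1/\omega$ for every mass vector. Thus $\Psi(z)<2\sigma-\sigma^2/\omega\le\omega$.
\end{proof}

\paragraph{Proof strategy.}
Suppose that $R$ is loopless. Let $\Gamma$ be its complement, and let $N(v)$
denote a neighbourhood in $\Gamma$. Then
\[
 z^{\T}Mz=\sum_vz_v^2+2\sum_{uv\in\Gamma}z_uz_v,
\]
and the balance equation at an edge $pq$ of $\Gamma$ reads
\begin{equation}\label{eq:balance}
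 z\big(N(p)\setminus\{q\}\big)=z\big(N(q)\setminus\{p\}\big).
\end{equation}
We first use \eqref{eq:key1} to exclude four small configurations, which splits
$R$ into three cliques. We then use \eqref{eq:key2} to determine the edges between
two of them. Finally, we bound the size of each clique in terms of $\Delta$.

\section{From reduced triples to boards}\label{sec:boards}

The following is the central structural result.

\begin{theorem}\label{thm:structure}
If $(R,m,w)$ is reduced and $R$ is loopless, then $R$ is a board.
\end{theorem}

In the next two subsections, $R$ is as in Theorem~\ref{thm:structure}. Vectors are
zero wherever no value is specified.

\subsection{The three cliques}

\begin{lemma}\label{lem:bipartite}
The graph $\Gamma$ is bipartite and has no induced $2K_2$.
\end{lemma}

\begin{proof}
In each of the following configurations in $\Gamma$, the vector $z$ is balanced at
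$pq$ and has $z^{\T}Mz\le0$, contrary to \eqref{eq:key1}.
\begin{enumerate}[label=(\roman*)]
\item For a triangle $pqu$, take $z=e_p-e_u$.
\item For an induced matching $\{pq,uv\}$, take $z=e_u-e_v$.
\item For an induced five-cycle $pquvu'$, take $z=e_u-e_v+e_{u'}$.
\end{enumerate}
A shortest odd cycle is induced, and an induced cycle of length at least seven
contains an induced $2K_2$. So $\Gamma$ has no odd cycle.
\end{proof}

Let $U$ be the set of isolated vertices of $\Gamma$. If $U=V(R)$, then $R$ is
complete and is a board. Otherwise, let $P,Q$ be a bipartition of $\Gamma-U$. The
sets $U,P,Q$ are cliques of $R$, and $U$ is completely joined to $P\cup Q$. Call
the edges of $R$ between $P$ and $Q$ \emph{cross edges}.

Since $\Gamma$ has no induced $2K_2$, the neighbourhoods on each side are nested.
This holds in $\Gamma$, and hence also in the graph of cross edges. In particular,
there are $p_0\in P$ and $q_0\in Q$ with $N(p_0)=Q$ and $N(q_0)=P$.

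\begin{lemma}\label{lem:noC4}
The cross edges contain no $K_{2,2}$, and $\omega=|U|+\max\{|P|,|Q|\}$.
\end{lemma}

\begin{proof}
Given a $K_{2,2}$, let $z$ be $1$ on its four vertices and $-1$ at $p_0$ and $q_0$.
Both sides of \eqref{eq:balance} at $p_0q_0$ equal $2$, and
$z^{\T}Mz=6+2(1-4)=0$. This contradicts \eqref{eq:key1}.

Consequently, a clique meeting both $P$ and $Q$ has only one vertex in one of
these sets. It also avoids $p_0$ and $q_0$, so it has at most $\max\{|P|,|Q|\}$
vertices outside $U$.
\end{proof}

\subsection{The cross edges}

For positive integers $a,b$ and $t=\max\{a,b\}$, we have
\begin{equation}\label{eq:arith}
 2t+t^2\Big(1-\frac1a-\frac1b\Big)\ge a+b-1 .
\end{equation}
Indeed, if $\min\{a,b\}=1$, then both sides equal $t$. Otherwise the left side is
at least $2t$.

\begin{lemma}\label{lem:star}
All cross edges have a common vertex.
\end{lemma}

\begin{proof}
Suppose not, and assume by symmetry that $|P|\ge|Q|$. Choose $p'\in P$ and
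$q'\in Q$, each meeting the most cross edges on its side. By nestedness, $p'q'$ is
a cross edge, and a cross edge avoiding both $p'$ and $q'$ would lie in a
$K_{2,2}$. Hence every cross edge contains $p'$ or $q'$. By assumption, there are
cross edges $p'q''$ and $p''q'$ with $q''\ne q'$ and $p''\ne p'$.

Put $A=N(q')$ and $B=P\setminus(A\cup\{p'\})$, and let $a=|A|$ and $b=|B|$. Both sets
are nonempty, since $p_0\in A$ and $p''\in B$. Also $N(q'')=A\cup B$. With
$t=\max\{a,b\}$, define
\[
 z=1\text{ on }U\cup\{p',q''\},\qquad z=-\frac ta\text{ on }A,\qquad
 z=\frac tb\text{ on }B,\qquad z_{q'}=1+t .
\]
Both sides of \eqref{eq:balance} at $p'q_0$ vanish. Within the support of $z$, the
edges of $\Gamma$ join $q''$ to $A\cup B$ and $q'$ to $A$. Hence, by \eqref{eq:arith},
\[
 \Psi(z)=|U|+2+(1+t)^2-\frac{t^2}a-\frac{t^2}b\ge|U|+a+b+2 .
\]
But $\omega=|U|+|P|=|U|+a+b+1$, contrary to \eqref{eq:key2}.
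\end{proof}

If there are no cross edges, then $R$ is of type (I). Otherwise, after
interchanging $P$ and $Q$ if necessary, all cross edges contain a vertex $q\in Q$. Put
\begin{equation}\label{eq:classes}
 P_1\coloneqq N(q),\qquad P_2\coloneqq P\setminus P_1,\qquad Q_1\coloneqq Q\setminus\{q\}.
\end{equation}
These three sets are nonempty, and $p_0\in P_1$.

\begin{lemma}\label{lem:degree}
We have $|P_1|=1$ or $|P_2|=1$.
\end{lemma}

\begin{proof}
Suppose that $a=|P_1|-1\ge1$ and $c=|P_2|\ge2$. Let $b=|Q_1|$ and $t=\max\{a,b\}$,
and define
\[
 z=1\text{ on }U,\qquad z=-\frac ta\text{ on }P_1\setminus\{p_0\},\qquad
 z=-\frac tb\text{ on }Q_1,\qquad z=1+t\text{ on }P_2\cup\{q\}.
\]
Both sides of \eqref{eq:balance} at $p_0q$ equal $-t$. Every $v\in P_2\cup\{q\}$ has
$z(N(v))=-t$, so it contributes $(1+t)^2$ to $\Psi(z)$ together with its edges in
$\Gamma$. Using $c\ge2$ and \eqref{eq:arith}, we obtain
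\begin{align*}
 \Psi(z)&=|U|+(c+1)(1+t)^2-4t-2t^2-\frac{t^2}a-\frac{t^2}b\\
 &=|U|+c+1+2(c-1)t+t^2\Big(c-1-\frac1a-\frac1b\Big)\ \ge\ |U|+a+b+c .
\end{align*}
On the other hand, $\omega=|U|+\max\{a+1+c,\,b+1\}\le|U|+a+b+c$. This contradicts
\eqref{eq:key2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
If there are cross edges, Lemma~\ref{lem:degree} shows that $R$ is of type (II)
when $|P_2|=1$ and of type (III) when $|P_1|=1$.
\end{proof}

\subsection{Bounding the size of the board}

\begin{theorem}\label{thm:board}
If $F$ has maximum degree at most $\Delta$ and $x\ge0$, then the infimum
$\delta_F(x)$ is attained on a board with at most $3\Delta+5$ vertices.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:basic}(i), Lemma~\ref{lem:reduce} and
Theorem~\ref{thm:structure}, the infimum may be taken over loopless boards.
Consider the sets $U,P,Q$ in type (I), and the sets
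$U,P\setminus\{p\},Q\setminus\{q\}$ in types (II) and (III). Each is a clique whose
vertices have the same neighbours outside it.

Suppose that one of these sets is $\{v_1,\dots,v_k\}$, where $k>\Delta+1$ and
$w_{v_1}\le\dots\le w_{v_k}$. Merge $v_{\Delta+1},\dots,v_k$ into a looped vertex $v^*$
which has their total mass and weight $w_{v_{\Delta+1}}$. Neither the defect nor
$m\cdot w$ increases. Given a homomorphism from $F$ to the new template, reassign
the vertices mapped to $v^*$ one at a time. Send each to a member of
$\{v_1,\dots,v_{\Delta+1}\}$ that is not currently the image of one of its at most
$\Delta$ neighbours. This gives a homomorphism to the old template of no greater
weight. Hence the new triple is feasible.

After treating the three sets, we have a board with at most $3(\Delta+1)+2$
vertices. There are finitely many such boards and we may assume $w\le1$, so the
infimum is attained by compactness.
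\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:formula}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $\varepsilon<1$. Put $\gamma=\varepsilon/6$, and take $\eta$ from
Lemma~\ref{lem:upper}. Apply Theorem~\ref{thm:board} to $H$ with $x=(1-\gamma)/n$.
By Lemma~\ref{lem:basic}(ii), the resulting triple has defect at most
$\delta_H(1/n)+2\gamma$. Lemma~\ref{lem:blowup} gives an $H$-free blow-up $G$ of its
board with
\begin{equation}\label{eq:lower}
 |G|\ge\big(1-\delta_H(1/n)\big)\frac{n^2}2-\gamma n^2-O(\Delta n).
\end{equation}
For large $n$, Lemma~\ref{lem:upper} now gives $|G|\ge\ex(n,H)-6\gamma n^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
Apply Lemma~\ref{lem:upper} and \eqref{eq:lower} to $H=sF$. Since
$\delta_{sF}(1/n)=\delta_F(s/n)$ and $\gamma$ is arbitrary, the asymptotic formula
follows. Attainment is Theorem~\ref{thm:board}.

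For a fixed board $R$, the vectors $w\ge0$ with $c_F(R,w)\ge1$ form a rational
polyhedron, and $m\cdot w$ is minimized at one of its vertices. Thus a finite
computable list of pairs $(R,w)$, with $w$ rational, suffices for all $x$. Add all
induced subtemplates to the list. By Lemma~\ref{lem:reduce}, for each $x$ there is
an optimal reduced triple $(R,m,w)$ with $(R,w)$ on the list.

If $m\cdot w<x$ or $w$ is constant, let $\mathcal A$ be the affine space defined by
$\mathbf 1\cdot z=1$. Otherwise, let $\mathcal A$ be defined by $\mathbf 1\cdot z=1$ and
$w\cdot z=x$. In either case $m$ is a local minimum of $z^{\T}Mz$ on $\mathcal A$. So
$y^{\T}Mm=0$ for every direction $y$ of $\mathcal A$, and \eqref{eq:reduced} shows
that $m$ is the unique stationary point on $\mathcal A$. It is therefore the
solution of a nonsingular rational linear system whose right side is affine in $x$.

We obtain finitely many computable affine functions $m(x)$. Each gives a feasible
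triple precisely on a closed interval, determined by $m(x)\ge0$ and
$m(x)\cdot w\le x$. Hence $\delta_F$ is the lower envelope of the rational quadratic
polynomials $m(x)^{\T}Mm(x)$ on these intervals.
\end{proof}

\section{Complete multipartite graphs}\label{sec:multipartite}

Let $F$ and $x$ be as in Theorem~\ref{thm:multipartite}, and write
$\sigma_j=a_1+\dots+a_j$. An \emph{$r$-clique} of a template is a multiset $K$ of $r$
pairwise adjacent vertices, so only looped vertices may be repeated. If its
weights are $\theta_1\le\dots\le\theta_r$, put
\[
 \val(K)\coloneqq a_r\theta_1+a_{r-1}\theta_2+\dots+a_1\theta_r .
\]
This is nondecreasing in each weight. Given a homomorphism from $F$, we may send
each class of $F$ to its lightest image. By the rearrangement inequality,
$c_F(R,w)$ is thus the least value of an $r$-clique.

Call a template \emph{pendant} if it is a loopless board of type (I) with
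$P=\{p\}$, $Q\ne\emptyset$ and $|U|\le r-2$. Call it \emph{complete} if any two
distinct vertices are adjacent.

\begin{lemma}\label{lem:pendant}
In the definition of $\delta_F(x)$ it suffices to use complete templates and
pendant templates.
\end{lemma}

\begin{proof}
Fix $N$, and take a feasible triple of least defect among those with $R$ loopless
and $v(R)\le N$. By Lemma~\ref{lem:reduce}, we may assume that it is reduced. By
Lemma~\ref{lem:basic}(i), it suffices to find a feasible complete or pendant
template with no greater defect. Suppose that $R$ is not complete, and use the
notation of Section~\ref{sec:boards}.

Adding an edge lowers the defect, so it must create an $r$-clique of value less
than $1$. This gives the following rule.
\begin{quote}
$(*)$\ \ If $u,u'$ are distinct and nonadjacent, and $v$ is adjacent to $u$ and to all
common neighbours of $u$ and $u'$, then $w_v>w_{u'}$.
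\end{quote}
Otherwise we could add the edge $uu'$, since $u'$ can be replaced by $v$ in every
new clique.

Suppose first that there are cross edges, and use the sets in \eqref{eq:classes}.
We may assume $|Q|\ge3$. Indeed, if $|P_1|=1$, then the indicator of
$U\cup P_2\cup\{q\}$ is balanced at $p_0q$, and \eqref{eq:key2} gives $|Q|>|P|\ge2$. If
$|P_1|\ge2$, then there is only one cross edge and we may interchange $P$ and $Q$.
Let $v$ be a lightest vertex of $P_2\cup Q_1$. If $v\in P_2$, then $(*)$ fails for
$u\in P_1$ and $u'\in Q_1$. If $v\in Q_1$, then it fails for $u\in Q_1\setminus\{v\}$ and
$u'\in P_2$.

Hence $R$ is of type (I). If $|P|,|Q|\ge2$, then $(*)$ fails with $v$ a lightest
vertex of $P\cup Q$, another vertex $u$ on its side, and $u'$ on the other side. So
we may assume $P=\{p\}$. Moreover $|Q|\ge2$, since otherwise the indicator of
$U\cup\{p\}$ contradicts \eqref{eq:key2}. If $|U|\le r-2$, we are done.

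Suppose that $|U|\ge r-1$, and let $U'$ consist of $r-2$ lightest vertices of $U$.
For each $q\in Q$, adding $pq$ creates a clique of value less than $1$, so
$\val(U'\cup\{p,q\})<1$. Compare this with the cliques $U'\cup\{p,u\}$ and
$U'\cup\{q',q\}$, where $u\in U\setminus U'$ and $q'\in Q\setminus\{q\}$. We find that
\[
 w_p<w_q<w_u\qquad\text{for all }q\in Q\text{ and }u\in U\setminus U' .
\]
Now add a loop at every vertex of $U\setminus U'$, and let $u_0$ be a lightest one.
In an $r$-clique avoiding $p$, the looped members can be replaced by unused
vertices of $U'\cup Q$. In an $r$-clique avoiding $Q$, they can be replaced by
distinct unused vertices of $U'\cup\{p,u_0\}$. Neither replacement increases the
value, so the triple remains feasible.

Apply Lemma~\ref{lem:reduce} again. The resulting template cannot contain $p$, a
vertex $q\in Q$ and a looped vertex $u$ simultaneously, because then $Me_u=0$ and
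$z=e_u$ contradicts \eqref{eq:key1}. It is therefore complete or pendant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:multipartite}]
We first show that $\delta_F(x)$ is at least the minimum in the theorem. Take a
feasible triple as in Lemma~\ref{lem:pendant}, with defect $D$. Let $K=V(R)$ if $R$
is complete, and $K=U\cup Q$ if $R$ is pendant. If $K$ contains no $r$-clique, then
neither does $R$, and the Motzkin--Straus theorem gives $D\ge1/(r-1)\ge\alpha_1$.

Otherwise, let $\theta_1\le\dots\le\theta_r$ be the $r$ smallest weights in $K$, counting
each looped vertex $r$ times. For $0\le t<\theta_r$, the set $Z_t=\{v\in K:w_v\le t\}$
has fewer than $r$ vertices and no loop. Feasibility gives
\[
 \int_0^{\theta_r}\sigma_{r-|Z_t|}\,dt\ge1,\qquad
 \int_0^{\theta_r}m(K\setminus Z_t)\,dt\le x .
\]
Hence, for some $j\in[r]$, there is a loopless set $Z\subseteq K$ of size $i=r-j$ with
$m(K\setminus Z)\le\xi_j$.

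If $R$ is complete and $j<r$, then $D\ge m(Z)^2/i\ge\alpha_j$. If $R$ is complete and
$j=r$, then $\xi_r=1$ and $\beta_r=0\le D$. If $R$ is pendant and $Z$ contains some
$q\in Q$, then
\[
 D\ge(m_p+m_q)^2+\sum_{v\in Z\setminus\{q\}}m_v^2\ge\alpha_j .
\]

It remains to treat a pendant template with $Z\subseteq U$. Here $h=j-2\ge|U\setminus Z|$.
Let $y,b,z,c$ be the masses of $P,Q,Z,U\setminus Z$, respectively. Then
\begin{equation}\label{eq:g}
 D\ge g\coloneqq y^2+2yb+\frac{z^2}i+\frac{c^2}h,\qquad y+b+z+c=1,\qquad b+c\le\xi_j .
\end{equation}
If $i=0$ or $h=0$, the corresponding variable is zero and its term is omitted. Take
a minimizer of $g$ over nonnegative variables under these constraints.

If $y=0$, we argue as for a complete template. If $b=0$, then
$g\ge1/(1+i+h)=1/(r-1)\ge\alpha_1$. So let $y,b>0$. Moving mass from $y$ to $b$ lowers
$g$, and therefore $b+c=\xi_j$. Moving mass between $y$ and $z$, and between $b$ and
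$c$, gives $z=i(y+b)$ and $c=hy$. There are four cases.

\medskip\noindent\textbf{Case 1: $j=2$.}
Here $b=\xi_2$ and $y+b=1/(r-1)$, so $g=\beta_2$.

\medskip\noindent\textbf{Case 2: $j=3$.}
Here $y=1-(r-2)\xi_3$ and $b=(r-1)\xi_3-1$, so $g=(1-b^2)/(r-1)=\beta_3$.

\medskip\noindent\textbf{Case 3: $j=r$.}
Here $y=1-\xi_r$ and $b=(r-1)\xi_r-(r-2)$, so $g=(1-b^2)/(r-1)=\beta_r$.

\medskip\noindent\textbf{Case 4: $h\ge2$ and $i\ge1$.}
Move from the minimizer by
\[
 t\Big(\frac i{i+1},\,-1,\,-\frac i{i+1},\,1\Big)
\]
in the coordinates $(y,b,z,c)$. The constraints and the relation $z=i(y+b)$ are
preserved, so the variables stay nonnegative for $0\le t\le b$. The change in $g$
has no linear term, and its quadratic coefficient is $1/h-i/(i+1)\le0$. At $t=b$ we
reach a minimizer with $b=0$, which was treated above.

\medskip
In Cases 1--3, the inequalities $y,b\ge0$ give exactly the conditions stated in the
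theorem. This proves the lower bound.

For the upper bound $\alpha_j$, join $r-j$ loopless vertices of weight $0$ and equal
mass, and one looped vertex of weight $1/\sigma_j$ and mass $\xi_j$, to form a
complete template. For $\beta_j$ with $j\in\{2,3,r\}$, take the type (I) board in
which $P$ is one loopless vertex, $Q$ is one looped vertex, and $U$ consists of $r-2$
loopless vertices. Choose $Z\subseteq U$ with $|Z|=r-j$. Give weight $0$ to $P\cup Z$
and weight $1/\sigma_j$ to the other vertices. Use the masses found in Cases 1--3,
spread equally within $Z$ and within $U\setminus Z$. In both constructions every
$r$-clique has at least $j$ members of weight $1/\sigma_j$, so the triple is feasible.
Its defect is $\alpha_j$ or $\beta_j$, respectively.
\end{proof}

For $F=K_r$ with $r\ge4$, the term $\beta_3$ can be omitted. On its range,
$X=(r-1)x$ satisfies $1/3\le X\le1/2$ and $3-1/X\le3/(r-1)\le2/\sqrt{r-1}$, which
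gives $\beta_2\le\beta_3$. For $K_3$ and $K_4$, the formula agrees with those of
\cite{ABHP2015} and \cite{HHLZ2025}.

\section{Boards with cross edges are needed}\label{sec:example}

Let $F_t$ consist of the complete tripartite graph with classes $A,B,C$ of size $t$
and one further vertex $v$ whose neighbourhood is $A$. Put $\kappa=1/t$ and
$x=(1-4\kappa)/(3t+1)$.

\begin{proposition}\label{prop:example}
For sufficiently large $t$, the value $\delta_{F_t}(x)$ is not attained on a board of
type \textup{(I)}.
\end{proposition}

\begin{proof}
Use the rescaled weights $W=(3t+1)w$. Feasibility means that $m\cdot W\le1-4\kappa$
and that every homomorphism has weight at least $3t+1$.

Consider the path $p_1p_2q\ell$ with a loop at $\ell$, which is a board of type (II).
Give it weights $0,0,1+\kappa,1$. Give $p_1,p_2,q$ masses $\kappa$, $3\kappa+2\kappa^2$,
$2\kappa$, and give $\ell$ the rest. Every homomorphism sends $A\cup B\cup C$ into
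$\{q,\ell\}$. If it sends $v$ elsewhere, then it sends $A$ to $q$. The triple is thus
feasible, and its defect is $8\kappa-26\kappa^2+O(\kappa^3)$.

We show that every feasible board of type (I) has defect
$D\ge8\kappa-25\kappa^2-O(\kappa^3)$. We may assume $D\le8\kappa$ and $m(P)\le m(Q)$.
Then $m(P)$ and all loopless masses are $O(\sqrt\kappa)$. For every $3$-clique
$\{a,b,c\}$ and every neighbour $p$ of $a$,
\begin{equation}\label{eq:triangle}
 W_p+t(W_a+W_b+W_c)\ge3t+1,\qquad\text{and hence}\qquad W_a+W_b+W_c\ge3 .
\end{equation}
For the second inequality, take $p=b$ to be a lightest member of the clique.

Let $\theta$ be the third smallest weight in $K=U\cup Q$, counting loops three times,
and put $E=\sum_{u\in K}m_u\max\{W_u-\theta,0\}$. By \eqref{eq:triangle}, $\theta\ge1$. The
vertices of $K$ lighter than $\theta$ are loopless, and their weights fall short of
$\theta$ by at most $3(\theta-1)$ in total. It follows that
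\begin{equation}\label{eq:deficit}
 \sum_{p\in P}m_p(1-W_p)\ge4\kappa+E+\frac{\theta-1}2 .
\end{equation}
Write $m(P)=4\kappa+\rho$. Then $\rho\ge\sum_{p\in P}m_pW_p+E+(\theta-1)/2$.

If some lightest vertex $u$ of $U$ is loopless, put $U'=U\setminus\{u\}$ and $y=m_u$.
Otherwise put $U'=U$ and $y=0$. Let $\mu=1-\min_{p\in P}W_p$, so $0<\mu\le1$. By
\eqref{eq:triangle}, all weights in $U'$ are at least $1+\mu/2$. Therefore
$E+(\theta-1)/2\ge\mu\,m(U')/4$, and \eqref{eq:deficit} gives $m(U')\le4\rho$. Now
\[
 8\kappa\ge D\ge2m(P)m(Q)+y^2\ge2m(P)-11m(P)^2+(y-m(P))^2 .
\]
Hence $m(P)=O(\kappa)$, $\rho=O(\kappa^2)$ and $y=O(\kappa)$.

The set $P_0=\{p\in P:W_p<1/2\}$ has mass at least $4\kappa-\rho$. By
\eqref{eq:triangle}, it consists of at most two vertices, none looped. Thus
\begin{equation}\label{eq:second-order}
 D\ge8\kappa-32\kappa^2+2\rho-8\kappa y+y^2+\sum_{p\in P_0}m_p^2-O(\kappa^3).
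\end{equation}
If $|P_0|=2$ and $y>0$, then $W_u>2$, so $\rho\ge y(2-\theta)$ and $y=O(\kappa^2)$. In
this case, and also when $y=0$, \eqref{eq:second-order} gives
$D\ge8\kappa-24\kappa^2-O(\kappa^3)$.

Finally, suppose that $P_0=\{p\}$ and $y>0$. Then $W_p\le\rho/m_p=O(\kappa)$. Apply
\eqref{eq:triangle} with $a=u$ and two other members of $K$ of weight at most $\theta$.
This gives $W_u\ge1+\kappa-O(\kappa^2)$, so $\rho\ge E\ge\kappa y-O(\kappa^3)$. By
\eqref{eq:second-order},
\[
 D\ge8\kappa-16\kappa^2-6\kappa y+y^2-O(\kappa^3)\ge8\kappa-25\kappa^2-O(\kappa^3).\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF1985}
J. Akiyama and P. Frankl, On the size of graphs with complete-factors,
\emph{J. Graph Theory} 9 (1985), 197--201.

\bibitem{ABHP2015}
P. Allen, J. B\"ottcher, J. Hladk\'y, and D. Piguet, A density Corr\'adi--Hajnal
theorem, \emph{Canad. J. Math.} 67 (2015), 721--758.

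\bibitem{CLZ2026}
M. Cao, H. Liu, and H. Zhang, A near-optimal linear range for the Erd\H{o}s
Matching Conjecture, arXiv:2608.19118.

\bibitem{CLSW2025}
N. Chen, X. Liu, L. Sun, and G. Wang, Tiling $H$ in dense graphs, arXiv:2501.11450.

\bibitem{CSW2026}
C. Chi, S. Sun, and Y. Wang, A proof of the Erd\H{o}s Matching Conjecture for large
matchings via sharp tail probability for sums of i.i.d.\ nonnegative random
variables, arXiv:2610.16203.

\bibitem{Erdos1962}
P. Erd\H{o}s, \"Uber ein Extremalproblem in der Graphentheorie,
\emph{Arch. Math.} 13 (1962), 222--227.

\bibitem{Erdos1965}
P. Erd\H{o}s, A problem on independent $r$-tuples,
\emph{Ann. Univ. Sci. Budapest. E\"otv\"os Sect. Math.} 8 (1965), 93--95.

\bibitem{EG1959}
P. Erd\H{o}s and T. Gallai, On maximal paths and circuits of graphs,
\emph{Acta Math. Acad. Sci. Hungar.} 10 (1959), 337--356.

\bibitem{ES1966}
P. Erd\H{o}s and M. Simonovits, A limit theorem in graph theory,
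\emph{Studia Sci. Math. Hungar.} 1 (1966), 51--57.

\bibitem{ES1946}
P. Erd\H{o}s and A. H. Stone, On the structure of linear graphs,
\emph{Bull. Amer. Math. Soc.} 52 (1946), 1087--1091.

\bibitem{Frankl2017}
P. Frankl, On the maximum number of edges in a hypergraph with given matching
number, \emph{Discrete Appl. Math.} 216 (2017), 562--581.

\bibitem{FM2017}
Z. F\"uredi and Z. Maleki, The minimum number of triangular edges and a
symmetrization method for multiple graphs, \emph{Combin. Probab. Comput.} 26
(2017), 525--535.

\bibitem{GH2012}
C. Grosu and J. Hladk\'y, The extremal function for partial bipartite tilings,
\emph{European J. Combin.} 33 (2012), 807--815.

\bibitem{HS1970}
A. Hajnal and E. Szemer\'edi, Proof of a conjecture of P. Erd\H{o}s, in
\emph{Combinatorial Theory and Its Applications II}, North-Holland, 1970, 601--623.

\bibitem{HHP2021}
J. Hladk\'y, P. Hu, and D. Piguet, Tilings in graphons,
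\emph{European J. Combin.} 93 (2021), 103284.

\bibitem{HHL2026}
J. Hou, C. Hu, and X. Liu, The Erd\H{o}s Matching Conjecture for $4$-uniform
hypergraphs, arXiv:2605.26060.

\bibitem{HHLZ2025}
J. Hou, C. Hu, X. Liu, and Y. Zhang, Density Hajnal--Szemer\'edi theorem for
cliques of size four, arXiv:2501.00801.

\bibitem{Komlos2000}
J. Koml\'os, Tiling Tur\'an theorems, \emph{Combinatorica} 20 (2000), 203--218.

\bibitem{Lang2023}
R. Lang, Tiling dense hypergraphs, arXiv:2308.12281.

\bibitem{Moon1968}
J. W. Moon, On independent complete subgraphs in a graph,
\emph{Canad. J. Math.} 20 (1968), 95--102.

\bibitem{MS1965}
T. S. Motzkin and E. G. Straus, Maxima for graphs and a new proof of a theorem of
Tur\'an, \emph{Canad. J. Math.} 17 (1965), 533--540.

\bibitem{Sz1978}
E. Szemer\'edi, Regular partitions of graphs, in \emph{Probl\`emes combinatoires et
th\'eorie des graphes}, CNRS, Paris, 1978, 399--401.

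\bibitem{Zykov1949}
A. A. Zykov, On some properties of linear complexes,
\emph{Mat. Sbornik} 24 (1949), 163--188.

\end{thebibliography}

\end{document}
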